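# Balian–Low theorems for wavelet Riesz bases: the admissible dilations and the Hardy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all pairs $(a,N)$ for which $L^2(\mathbb R)$ has a well-localized wavelet Riesz basis with dilation $a>1$ and $N$ generators. Such a basis exists if and only if $a$ is algebraic and $p(1)$ divides $N$, where $p$ is the minimal polynomial of $a$ over $\mathbb Z$. In particular, a single Schwartz Riesz wavelet exists if and only if $1/(a-1)$ is an algebraic integer. We also prove that every wavelet Riesz basis of the Hardy space has a generator with $\int|x||\psi(x)|^2dx=\infty$. The weight $|x|$ is sharp in both results.

## 1. Introduction

For $a>1$ and $\Psi=(\psi^1,\dots,\psi^N)$ in $L^2(\mathbb R)$, put
$$\psi_{j,k}(x)=a^{j/2}\psi(a^jx-k),\qquad \mathcal W_a(\Psi)=\{\psi^l_{j,k}: j,k\in\mathbb Z,\ 1\le l\le N\}.$$
We write $\hat f(\xi)=\int f(x)e^{-2\pi ix\xi}dx$ and consider two localization conditions:
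$$\text{(T)}\quad \int|x|\,|\psi(x)|^2dx<\infty,\qquad\qquad \text{(F)}\quad\int\log(2+|\xi|)\,|\hat\psi(\xi)|^2d\xi<\infty .$$

Hardin, Northington and Powell [HNP] showed that (T) is the sharp Balian–Low threshold for shift-invariant spaces. Suppose the lattice translates of finitely many functions form a frame for a space that is invariant under a finer lattice. Then either the index of the two lattices divides the minimal number of generators, or some generator violates (T). The reason is that an integer-valued rank function cannot jump.

Lattice arguments of this kind also underlie the answers to two classical questions about *orthonormal* wavelets.

* **Which dilations admit well-localized wavelet bases?** Auscher [A1] constructed Schwartz orthonormal wavelets for all rational $a$. Daubechies [D, Ch. 1] asked about irrational $a$. After a partial result of Chui and Shi [CS], Bownik [B1] proved that no irrational $a$ admits well-localized orthonormal wavelets. See [BR, B2] for recent accounts.
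* **Does the Hardy space** $H^2=\{f\in L^2:\operatorname{supp}\hat f\subset[0,\infty)\}$ **have one?** Auscher [A2] answered this question of Meyer. There is no orthonormal wavelet for $H^2$ with $|\hat\psi|$ continuous and $O(|\xi|^{-1/2-\varepsilon})$. Whether $H^2$ has a Schwartz *Riesz* wavelet is a problem going back to Seip [S]; see [BR].

These methods do not apply to general Riesz bases. The dual basis need not be a wavelet system, and for irrational $a$ two consecutive scales share no lattice. To my knowledge, both questions have remained open for Riesz bases. We answer both.

**Theorem 1.** *Let $a>1$ and $N\ge1$. The following are equivalent.*

1. *$\mathcal W_a(\Psi)$ is a Riesz basis of $L^2(\mathbb R)$ for some $\psi^1,\dots,\psi^N$ satisfying* (T) *and* (F).
2. *The same holds with $\hat\psi^1,\dots,\hat\psi^N\in C_c^\infty(\mathbb R\setminus\{0\})$.*
3. *$a$ is algebraic and $p(1)$ divides $N$, where $p\in\mathbb Z[x]$ is the minimal polynomial of $a$ with coprime coefficients.*

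The number $1/(a-1)$ has minimal polynomial $x^{\deg p}p(1+1/x)$, with leading coefficient $p(1)$. Hence **a single Schwartz Riesz wavelet exists exactly when $1/(a-1)$ is an algebraic integer.** One generator suffices for $\sqrt2$, for every $2^{1/n}$, and for the golden ratio. The dilation $\sqrt3$ requires an even number of generators, and no finite number works for $\pi$. The answer is therefore very different from the orthonormal one.

**Theorem 2.** *Let $a>1$. If $\psi^1,\dots,\psi^N\in H^2$ satisfy* (T), *then $\mathcal W_a(\Psi)$ is not a Riesz basis of $H^2$.*

**Sharpness.** In neither theorem can $|x|$ be replaced by $|x|^s$ with $s<1$. If $\hat\psi$ is the indicator of a finite union of bounded intervals, then (F) holds and $\int|x|^s|\psi|^2<\infty$ for $0\le s<1$. The interval $[\frac1{a-1},\frac a{a-1}]$ gives an orthonormal wavelet for $H^2$. For every $a\ge2$, the Dai–Larson set [DL]
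$$\Big[-\tfrac a{a+1},-\tfrac1{a+1}\Big]\cup\Big[\tfrac1{a^2-1},\tfrac1{a+1}\Big]\cup\Big[\tfrac a{a+1},\tfrac{a^2}{a^2-1}\Big]$$
gives an orthonormal wavelet for $L^2(\mathbb R)$. I do not know whether (F) can be omitted from Theorem 1.

**Method.** Put $M=\mathbb Z[a,a^{-1}]$ and $\mathbb K=\mathbb Q(a)$. By Gauss's lemma, $M/(a-1)M$ is $\mathbb Z/p(1)\mathbb Z$ for algebraic $a$. It is $\mathbb Z$ for transcendental $a$. So condition 3 is equivalent to
$$\frac N{a-1}\in M.\tag{1}$$

For necessity, we replace the rank function of [HNP] by the density of the orthogonal complement of the fine scales. We show that this density lies in $M$ and equals $N/(a-1)$. The idea is that of gap labelling [JM], and the determinant we use is modelled on Resta's polarization [R].

For sufficiency, we construct a wavelet set whose endpoints avoid $\mathbb K$, using a continuous form of augmenting paths. We then smooth it, in the spirit of Meyer's wavelet and of [DL].

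Theorem 2 is an index-theoretic relative of Battle's commutator argument [Ba]. For index obstructions to localized bases in another setting, see [LT].

Besides standard facts on trace ideals, we use two classical theorems.

* **Toeplitz index theorem** ([Do, Ch. 7], transferred to the line). If $u$ is continuous and nowhere zero on $\mathbb R\cup\{\infty\}$, the compression of multiplication by $u$ to $H^2$ is Fredholm. Its index is minus the winding number of $u$.
* **Bohr–van Kampen theorem** [K]. A continuous nowhere zero function on a compact connected abelian group has the form $\chi e^h$, with $\chi$ a character and $h$ continuous.

## 2. Two estimates

Functions act on $L^2$ by multiplication, and HS stands for Hilbert–Schmidt. We allow real $k$ in $\psi_{j,k}$. A *test multiplier* is a constant plus a function in $C_c^\infty(\mathbb R)$. We write $u_R(x)=u(x/R)$.

**Lemma 3.** *If $\psi$ satisfies* (T) *and $u$ is a test multiplier, then for $R\ge1$*
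$$\sum_{j\ge0}\ \sup_{t}\sum_{k\in t+\mathbb Z}\big\|(u_R-u_R(a^{-j}k))\psi_{j,k}\big\|^2\le C_{u,a}\int\min(|y|,y^2/R)\,|\psi(y)|^2dy .$$
*The right side tends to $0$ as $R\to\infty$.*

*Proof.* The inner sum equals
$$\int|\psi(y)|^2\sum_{k}\big|u_R(a^{-j}(k+y))-u_R(a^{-j}k)\big|^2dy.$$
For fixed $y$, at most $CRa^j$ terms are nonzero, and each is at most $C\min(1,y^2/(Ra^j)^2)$. Now use
$$\sum_{j\ge0}\min\big(Ra^j,\ y^2/(Ra^j)\big)\le C\min(|y|,y^2/R).$$
The last assertion follows by dominated convergence. ∎

For a bounded interval $I$ and any $j,t$, we have
$$\sum_{k\in t+\mathbb Z}\|1_I\psi_{j,k}\|^2=\int_{a^jI}\sum_{k\in t+\mathbb Z}|\psi(y-k)|^2dy\le(1+a^j|I|)\|\psi\|^2.\tag{2}$$

**Lemma 4.** *If $\psi$ satisfies* (F), *then $\sum_{j<0}\sup_t\sum_{k\in t+\mathbb Z}\|1_I\psi_{j,k}\|^2<\infty$.*

*Proof.* For $j=-n$, write $\psi=f+g$ with $\hat f=\hat\psi\,1_{\{|\xi|\le a^{n/2}\}}$. Then
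$$\sum_k|f(y-k)|^2\le\|f\|^2+2\|f\|\|f'\|\le Ca^{n/2}.$$
Apply the identity in (2) to $f$ and the inequality to $g$. The $j$-th term is at most $Ca^{-n/2}+C\int_{|\xi|>a^{n/2}}|\hat\psi|^2$. This is summable in $n$ by (F). ∎

## 3. Proof of Theorem 2

Suppose the synthesis operator $T:\ell^2\to H^2$, $Te_{j,k,l}=\psi^l_{j,k}$, is an isomorphism. Let $u=e^{2\pi i\phi}$, where $\phi$ is smooth and real, $\phi=0$ on $(-\infty,1]$, and $\phi=1$ on $[a,\infty)$. Let $D$ be the diagonal unitary with entries $u(a^{-j}k)$.

We claim that $uT-TD:\ell^2\to L^2$ is HS. The columns with $j\ge0$ are square summable by Lemma 3. If $j<0$, then $a^{-j}k\notin(1,a)$, so the column is $(u-1)\psi^l_{j,k}$. These columns are square summable because
$$\sum_{j<0}\sum_{k\in\mathbb Z}\int_1^a|\psi^l_{j,k}|^2=\sum_{j<0}\int_{a^j}^{a^{j+1}}\sum_{k\in\mathbb Z}|\psi^l(y-k)|^2dy=\|\psi^l\|^2 .$$

Hence the compression of $u$ to $H^2$ is a compact perturbation of the invertible operator $TDT^{-1}$, and has index $0$. Since $u$ has winding number $1$, this contradicts the Toeplitz index theorem. ∎

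## 4. Necessity in Theorem 1

The implication 2 ⇒ 1 is trivial. In this section we assume condition 1 and prove (1).

### Step 1. Limits of translates of the basis

Let $\Omega$ be the closure of $\{\omega(s)=(a^js)_{j\in\mathbb Z}:s\in\mathbb R\}$ in $(\mathbb R/\mathbb Z)^{\mathbb Z}$. It is a compact connected abelian group. Each of its characters satisfies $\chi(\omega(s))=e^{2\pi ims}$ for some $m\in M$. Let $\tilde\Omega\subset\mathbb R^{\mathbb Z}$ be the preimage of $\Omega$, with the product topology. For $\omega\in\tilde\Omega$ put
$$T_\omega e_{j,k,l}=\psi^l_{j,k+\omega_j}.$$

If $\omega$ lies over some $\omega(s)$, these vectors are a reindexed translate of the basis. So, on a dense subset of $\tilde\Omega$, the operators $T_\omega$ and $T_\omega^*$ are uniformly bounded above and below. The columns are continuous in $\omega$. Hence $T_\omega$ is uniformly bounded and strongly continuous on all of $\tilde\Omega$.

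The adjoint is strongly continuous too. For one level $j$, the coefficient sequence of $f$ is continuous in $\omega$, since it is the original coefficient sequence of a translate of $f$. It remains to see that the levels $j<-J$ and $j>J$ contribute uniformly little for large $J$. Each tail may be checked on a dense set of $f$.

* For $j<-J$, take $f$ compactly supported and use Lemma 4.
* For $j>J$, take $\hat f$ bounded and compactly supported. For large $j$, Parseval's identity gives
$$\sum_{k\in t+\mathbb Z}|\langle f,\psi^l_{j,k}\rangle|^2=\int|\hat f(\xi)|^2|\hat\psi^l(a^{-j}\xi)|^2d\xi .$$
This is independent of $t$, and is summable in $j$ because it is so for $t=0$.

The lower bounds therefore pass to the limit, and all $T_\omega$ are uniformly invertible.

Call a family of operators *regular* if it is uniformly bounded and both it and its adjoint are strongly continuous. Products and uniformly bounded inverses of regular families are regular. Multiplying an HS-continuous family by a regular family, on either side, preserves HS-continuity.

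### Step 2. The complement of the fine scales

Let $S_\omega$ be the restriction of $T_\omega$ to the coordinates $j\ge0$. Define the regular families
$$S_\omega^\dagger=(S_\omega^*S_\omega)^{-1}S_\omega^*,\qquad Q_\omega=S_\omega S_\omega^\dagger,\qquad P_\omega=1-Q_\omega .$$
Then $Q_\omega$ is the orthogonal projection onto the range of $S_\omega$. So $P_\omega$ and $Q_\omega$ depend only on the image of $\omega$ in $\Omega$.

Let $u$ be a test multiplier, and let $D_\omega$ be diagonal with entries $u_R(a^{-j}(k+\omega_j))$. By (2) and continuity of translation, each level of $u_RS_\omega-S_\omega D_\omega$ is HS-continuous in $\omega$. By Lemma 3, so is the whole operator. We have
$$P_\omega u_RQ_\omega=P_\omega(u_RS_\omega-S_\omega D_\omega)S_\omega^\dagger .$$
Apply this also to $\bar u$ and take adjoints. It follows that $[u_R,P_\omega]$ is HS-continuous, and
$$\lim_{R\to\infty}\ \sup_{\omega}\|[u_R,P_\omega]\|_{HS}=0.\tag{3}$$

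Let $\Pi_-$ be the coordinate projection onto $j<0$. Since $P_\omega=P_\omega T_\omega \Pi_-T_\omega^{-1}$,
$$uP_\omega=[u,P_\omega]\,T_\omega \Pi_-T_\omega^{-1}+P_\omega\,(uT_\omega \Pi_-)\,T_\omega^{-1}.$$
For compactly supported $u$, the factor $uT_\omega \Pi_-$ is HS-continuous by (2) and Lemma 4. Therefore $1_IP_\omega$ is HS-continuous on $\Omega$ for every bounded interval $I$.

Write $P,Q$ for the projections at $\omega=0$, and define a measure on $\mathbb R$ by
$$\mu(E)=\operatorname{tr}(P1_EP).$$
The projection $P_{\omega(s)}$ is $P$ conjugated by translation by $s$. Compactness of $\Omega$ thus gives $\sup_s\mu([s,s+1])<\infty$.

### Step 3. The density of $\mu$ lies in $M$

Fix a smooth real $\phi$ with $\phi=0$ on $(-\infty,0]$ and $\phi=1$ on $[1,\infty)$. Put $U=e^{-2\pi i\phi}$, a test multiplier. By Step 2, the Fredholm determinant
$$\Theta_R(\omega)=\det\big(1+P_\omega(U_R-1)P_\omega\big)$$
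is defined and jointly continuous in $(R,\omega)$.

By (3), there is $R_0$ such that $\|[U_R,P_\omega]\|\le1/2$ for all $R\ge R_0$ and all $\omega$. Since $U_R$ is unitary, $P_\omega U_RP_\omega$ is then invertible on the range of $P_\omega$, with inverse of norm at most $2$. So $\Theta_R$ has no zeros.

By the Bohr–van Kampen theorem, a continuous logarithm of $\theta_R(s)=\Theta_R(\omega(-s))$ satisfies
$$\log\theta_R(s)=2\pi i\,m s+O_R(1)\qquad\text{for some } m\in M.$$
For $R'$ near $R$, the quotient $\Theta_{R'}/\Theta_R$ is uniformly close to $1$. Hence $m$ is locally constant in $R$, and so is the same for all $R\ge R_0$.

Put $U^s(x)=U_R(x-s)$ and $g^s(x)=R^{-1}\phi'((x-s)/R)$. Then $\theta_R(s)=\det(1+P(U^s-1)P)$ and $\partial_sU^s=2\pi iU^sg^s$. With inverses taken on the range of $P$,
$$\frac{\theta_R'(s)}{2\pi i\,\theta_R(s)}=\operatorname{tr}\big((PU^sP)^{-1}PU^sg^sP\big)=\int g^s\,d\mu+\operatorname{tr}\big((PU^sP)^{-1}(PU^sQ)(Qg^sP)\big).$$
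By (3), the last term is bounded, uniformly in $s$, by a number $\varepsilon_R$ that tends to $0$ as $R\to\infty$.

Integrate over $0\le s\le L$. Since $\mu$ is translation bounded, $\int_0^L\!\int g^s\,d\mu\,ds=\mu([0,L])+O(R)$. Thus
$$|mL-\mu([0,L])|\le\varepsilon_RL+O_R(1).$$
Divide by $L$, let $L\to\infty$, and then let $R\to\infty$. We obtain
$$\lim_{L\to\infty}\mu([0,L])/L=m\in M.\tag{4}$$

### Step 4. Computing the density

Fix a real $v\in C_c^\infty(0,1)$ with $\int v^2=1$. By (4) and integration by parts,
$$\|v_RP\|_{HS}^2=\int v_R^2\,d\mu=mR+o(R).$$
Let $P'$ be the projection onto the orthogonal complement of the levels $j\ge1$. It is $P$ conjugated by $f\mapsto a^{1/2}f(a\,\cdot)$, so $\|v_RP'\|_{HS}=\|v_{aR}P\|_{HS}$. The projection $\Delta=P'-P$ therefore satisfies
$$\|v_R\Delta\|_{HS}^2=(a-1)mR+o(R),\qquad \|[v_R,\Delta]\|_{HS}\to0.\tag{5}$$

Let $Z$ be the synthesis operator of level $0$. By the Riesz basis property, $G=\Delta Z$ is an isomorphism from $\ell^2(\mathbb Z)^N$ onto the range of $\Delta$. Let $D$ be diagonal with entries $v_R(k)$. Lemma 3 gives $\|v_RZ-ZD\|_{HS}\to0$. With (5), this yields
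$$\|G^{-1}(\Delta v_R\Delta)G-D\|_{HS}\to0.$$
Since $\operatorname{tr}D^2=N\sum_kv(k/R)^2=NR+o(R)$, we conclude that
$$\|v_R\Delta\|_{HS}^2=\operatorname{tr}\big((\Delta v_R\Delta)^2\big)+o(1)=NR+o(R).$$
Comparison with (5) gives $(a-1)m=N$, which proves (1). ∎

## 5. Smoothing a generic wavelet set

From now on, a *set* is a finite union of nondegenerate compact intervals in $\mathbb R\setminus\{0\}$. Identities between step functions hold almost everywhere. Write
$$\operatorname{Per}w(\xi)=\sum_{k\in\mathbb Z}w(\xi+k),\qquad \operatorname{Dil}w(\xi)=\sum_{j\in\mathbb Z}w(a^j\xi).$$
Call $W$ a *generic wavelet set of order $N$* if $\operatorname{Per}1_W=N$, $\operatorname{Dil}1_W=1$, and no boundary point of $W$ lies in $\mathbb K$.

For example, let $a=(3+\sqrt5)/2$ and $v=\sqrt6$. Using $a+1/a=3$, one checks that
$$[v-a,\ v/a-1]\cup[v-2,\ v+1-a]\cup[v/a,\ a(v-2)]\cup[a(v-2)+1,\ v]$$
is a generic wavelet set of order $1$.

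**Proposition 5.** *If a generic wavelet set of order $N$ exists, then condition 2 of Theorem 1 holds.*

*Proof.* **Tiles.** Cut $W$ at every point congruent modulo $1$ to a boundary point. Each resulting arc of $\mathbb R/\mathbb Z$ is covered by exactly $N$ pieces. So we can colour the pieces with $l=1,\dots,N$ in such a way that each colour tiles $\mathbb R/\mathbb Z$.

A *tile* is an interval $J=[\alpha_J,\beta_J]=a^jI$, where $I$ is a piece. It has level $j$ and the colour of $I$, and its endpoints lie outside $\mathbb K$. The tiles partition $\mathbb R\setminus\{0\}$. Those of level $j$ and colour $l$ partition a circle $C_{j,l}=\mathbb R/a^j\mathbb Z$.

Let $\sigma J$ be the right neighbour of $J$ on the line, and $\rho J$ its right neighbour on its circle. Both maps are bijections commuting with dilation by $a$. Put $\kappa=\sigma\rho^{-1}$. Then
$$\alpha_{\kappa J}=\beta_{\rho^{-1}J}\in\alpha_J+M.$$
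There are finitely many tiles up to dilation, so some power $\kappa^\nu$, $\nu\ge1$, maps each $J$ to a dilate $a^sJ$. Then $(a^s-1)\alpha_J\in M$. As $\alpha_J\notin\mathbb K$, this forces $s=0$. Thus $\kappa^\nu=\mathrm{id}$.

Put $\varepsilon_J=\varepsilon\min_i|\kappa^iJ|$, with $\varepsilon>0$ so small that $\varepsilon_J,\varepsilon_{\sigma J}<|J|/3$ for all $J$. Then
$$\varepsilon_{aJ}=a\varepsilon_J,\qquad \varepsilon_{\kappa J}=\varepsilon_J,\qquad \varepsilon_{\rho J}=\varepsilon_{\sigma J}.$$

**The generators.** Choose a smooth $\eta:\mathbb R\to[0,1]$ with $\eta=0$ on $(-\infty,-1]$ and $\eta=1$ on $[0,\infty)$. Choose $|\zeta|=1$ with $(-\zeta)^\nu\ne1$. Take smooth functions $h_J$ such that $|h_J|=1$ on $J$, $h_{aJ}(a\xi)=h_J(\xi)$, and
$$h_J(\alpha_J+t\varepsilon_J)=\eta(t)\quad(t\le1),\qquad h_J(\beta_J+t\varepsilon_{\sigma J})=\zeta\eta(-t)\quad(t\ge-1).$$
Let $\hat\psi^l$ be the sum of $h_I$ over the pieces $I$ of colour $l$. Then $\hat\psi^l\in C_c^\infty(\mathbb R\setminus\{0\})$.

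**Invertibility.** The functions $a^{-j/2}e^{-2\pi ika^{-j}\xi}$, $k\in\mathbb Z$, form an orthonormal basis of $L^2(C_{j,l},d\xi)$. So, up to unitaries, the synthesis operator of $\mathcal W_a(\Psi)$ is
$$\mathcal T:\bigoplus_{j,l}L^2(C_{j,l})\to L^2(\mathbb R),\qquad \mathcal Tf=\sum_Jh_Jf_J .$$
Here $f_J$ is the component of $f$ on the circle of $J$, viewed as a periodic function.

Because $\varepsilon_{\rho J}=\varepsilon_{\sigma J}$, both the line and the disjoint union of the circles are partitioned into the *cores* $[\alpha_J+\varepsilon_J,\beta_J-\varepsilon_{\sigma J}]$ and the *collars* $\alpha_J+\varepsilon_J[-1,1]$. On the core of $J$ we have $\mathcal Tf=h_Jf_J$, so $\mathcal T$ acts unitarily on the cores.

On the collar of $J$ in the line, only $h_J$ and $h_{\sigma^{-1}J}$ contribute. On the circle of $\sigma^{-1}J$, the point $\alpha_J$ is the left endpoint of $\rho\sigma^{-1}J=\kappa^{-1}J$. Writing $F_J(t)=f_J(\alpha_J+t\varepsilon_J)$, we get
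$$(\mathcal Tf)(\alpha_J+t\varepsilon_J)=\eta(t)F_J(t)+\zeta\eta(-t)F_{\kappa^{-1}J}(t),\qquad|t|\le1 .$$
Thus on the collars $\mathcal T$ acts as $\eta(t)+\zeta\eta(-t)V$. Here $V$ is a permutation operator with $V^\nu=1$, unitary on $\ell^2$ with weights $\varepsilon_J$.

The eigenvalues are $\eta(t)+\zeta\eta(-t)\lambda$ with $\lambda^\nu=1$. They never vanish, because $\max(\eta(t),\eta(-t))=1$ and $\zeta\lambda\ne-1$. By compactness they are bounded away from zero. Hence $\mathcal T$ is bounded and invertible. ∎

## 6. Existence of generic wavelet sets

The following proposition completes the proof of Theorem 1.

**Proposition 6.** *If $b=N/(a-1)$ lies in $M$, there is a generic wavelet set of order $N$.*

Suppose first that $a=r/s$ in lowest terms. Then $N=n(r-s)$ for an integer $n$. Choose irrational $u,v>0$ with $u+v=n$. The set $[-ru,-su]\cup[sv,rv]$ tiles by dilation and has measure $N$. Its periodization has no jumps, so it is as required.

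Now let $a$ be an irrational algebraic number. Then $b$ is irrational and $ab=b+N$. Fix an integer $q\in(b,ab)$. We write $\equiv$ for congruence modulo $\mathbb Z$, both for points and for intervals.

Call a set $W\subset(0,\infty)$ *admissible* if:

* $\operatorname{Per}1_W=N$ and $\operatorname{Dil}1_W=1_{(0,\infty)}$;
* $q$ is an interior point of $W$;
* the boundary points of $W$ in $\mathbb K$ are exactly $b$, a left endpoint, and $ab$, a right endpoint.

The interval $[b,ab]$ is admissible. We will cover the negative half-line by adding a tiny interval near $0$. This creates an excess in the periodization, which we transport to $b$ and cancel there. The main work is to prepare the route.

**Chains.** A *chain* is a sequence of intervals $I_0,\dots,I_r$, together with integers $e_i$, such that $I_{i+1}\equiv a^{e_i}I_i$. To *switch* the chain is to add $\sum_{i<r}(1_{a^{e_i}I_i}-1_{I_i})$ to $1_W$. This preserves $\operatorname{Dil}$ and changes $\operatorname{Per}$ by
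$$\operatorname{Per}(1_{I_r}-1_{I_0}).$$
Suppose we switch several chains, and all the subtracted intervals lie in $W$ and have disjoint interiors. Then the result is a nonnegative integer-valued function with $\operatorname{Dil}\le1$. It is therefore again the indicator of a set.

**Lemma 7.** *There is a sign $\varsigma\in\{\pm1\}$ with the following property. For every $\gamma>0$ there are integers $1/\gamma<m_1<\dots<m_r$ and a number $\tau$ such that*
$$0<\varsigma\tau<\gamma,\qquad \tau\equiv q\sum_{s=1}^ra^{m_1+\dots+m_s}.$$

*Proof.* The numbers $qa^n$, $n\ge1$, take infinitely many values modulo $1$. Otherwise, for a Galois conjugate $a'\ne a$, the sequence $u_n=a^n-a'^n$ would be bounded. But $u_{n+1}-a'u_n=a^n(a-a')$ is unbounded.

We can therefore choose positive integers $n_i$, with $n_{i+1}>2n_i$, so that the sums $q(a^{n_1}+\dots+a^{n_i})$ are distinct modulo $1$. Their fractional parts have a strictly monotone subsequence, which converges. Let $\tau$ be the difference of two consecutive terms far out in this subsequence. Then $\tau\equiv q(a^{n_{i+1}}+\dots+a^{n_{i+r}})$ for some large $i$ and some $r\ge1$. Take $m_1=n_{i+1}$, and $m_s=n_{i+s}-n_{i+s-1}$ for $s\ge2$. ∎

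Say that two positive numbers *conflict* if their difference is in $\mathbb Z$ or their ratio is in $a^{\mathbb Z}$.

**Lemma 8 (insertion).** *Let $W$ be admissible, and let $F\ni q$ be a finite subset of its interior. Let $\xi\in\mathbb K$ be positive and in conflict with no point of $F\cup\{b\}$. Then some admissible set contains $F\cup\{\xi\}$ in its interior.*

*Proof.* By the two tiling properties, $W$ contains points $z_1=a^{-d}\xi$ and $z_2\equiv\xi$. They lie in $\mathbb K\setminus(F\cup\{b,ab\})$, so they are interior points. Assume first that $z_1\ne z_2$.

Choose $\delta>0$ such that $q+\delta<aq$ and $(q,q+\delta]$ lies in $\operatorname{int}W\setminus(F\cup\{z_1,z_2\})$. Fix $i$ with $a^{-i}q<\delta$. For a large integer $j$, put
$$z_3=q+a^{i-j-d}z_2,\qquad z_4=q+a^{-i}z_3,\qquad z_0=a^{-j}(z_1+k),$$
where $k\in\mathbb Z$ is chosen so that $0<\varsigma(z_0-z_4)\le a^{-j}$. As $j\to\infty$, we have $z_3\downarrow q$ and $z_0,z_4\to q+a^{-i}q$. Fix $j$ so large that
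$$q<z_3<\min(z_0,z_4)<\max(z_0,z_4)<q+\delta .$$

Apply Lemma 7 with a small $\gamma$. Let $E$ be an interval of length $a^{j+d}|\tau|$ that contains $\xi$ in its interior and has endpoints outside $\mathbb K$. We switch two chains.

*The first chain* is
$$E_0=a^{-j}(a^{-d}E+k),\qquad E_1=a^{-d}E,\qquad E_2=E+z_2-\xi,$$
$$E_3=q+a^{i-j-d}E_2,\qquad E_4=q+a^{-i}E_3,$$
with exponents $j,\ d,\ i-j-d,\ -i$. Each $E_n$ contains $z_n$, and $|E_0|=|E_4|=|\tau|$. Switching this chain adds $a^dE_1=E$ to the set and changes $\operatorname{Per}$ by $\operatorname{Per}(1_{E_4}-1_{E_0})$.

*The second chain* undoes this change. Let $H$ be the convex hull of $E_0\cup E_4$, and let $I_0=\overline{H\setminus E_0}$. Since $z_0-z_4$ has the sign of $\tau$, we have $I_0+\tau=\overline{H\setminus E_4}$. Put
$$I_s=q+a^{-m_s}I_{s-1}\quad(1\le s\le r),\qquad I_{r+1}=I_0+\tau .$$
This is a chain, because
$$a^{m_1+\dots+m_r}I_r=I_0+q\sum_{s=1}^ra^{m_1+\dots+m_s}\equiv I_0+\tau.$$
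Switching it changes $\operatorname{Per}$ by $\operatorname{Per}(1_{I_0+\tau}-1_{I_0})=\operatorname{Per}(1_{E_0}-1_{E_4})$. So the two changes cancel.

The subtracted intervals are $E_1,E_2,E_3$, the two parts $E_0,I_0$ of $H$, and $I_1,\dots,I_r$. As $\gamma\to0$, the intervals $E_1,E_2,E_3,H$ shrink to $z_1,z_2,z_3$ and the segment between $z_0$ and $z_4$. These are disjoint compact subsets of $\operatorname{int}W\setminus F$.

For small $\gamma$ and $1\le s\le r$, induction gives $I_s\subset q+a^{-m_s}[q,q+\delta]$. These intervals are pairwise disjoint, since $q+\delta<aq$ and the $m_s$ are distinct. They lie strictly between $q$ and $E_3$, since $m_1>1/\gamma$.

So for small $\gamma$ the switches produce a set that contains $F\cup\{\xi\}$ in its interior. Every interval added or subtracted has its endpoints outside $\mathbb K$. Hence the new set is admissible.

Finally, suppose $z_1=z_2$. Choose a positive $\tilde\xi\equiv\xi$ outside $a^{\mathbb Z}(F\cup\{b,\xi\})$. The case already proved applies to $\tilde\xi$, with the same $z_2$, because $z_2\in a^{\mathbb Z}\xi$. In the resulting set it applies to $\xi$, with the same $F$ and with $z_2=\tilde\xi$. ∎

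**Lemma 9 (the route).** *There are positive numbers $\xi_0=q,\xi_1,\dots,\xi_n\in M$ and integers $e_0,\dots,e_n$ such that*
$$\xi_{i+1}\equiv a^{e_i}\xi_i\quad(0\le i<n),\qquad a^{e_n}\xi_n\equiv b,\tag{6}$$
*and no two of $\xi_0,\dots,\xi_n,b$ conflict.*

*Proof.* We first find a positive sequence in $M$ that starts at $q$ and satisfies (6) and
$$\xi_i\notin\mathbb Z\cup a^{\mathbb Z}b\qquad(1\le i\le n).\tag{7}$$

Since $b\in M$, it is a finite sum of terms $ca^j$ with $c,j\in\mathbb Z$. Let $u,v\in[L,2L]$ be integers, with $L$ large. Starting from $y_0=q$, add in turn $ua$, then $v$, then the terms of $b$, and then $-ua$. This gives positive numbers
$$y_i=y_{i-1}+c_ia^{j_i}\quad(1\le i\le n),\qquad y_n=q+v+b.$$
With $j_0=0$, the numbers $\xi_i=a^{-j_i}y_i$ satisfy (6).

Each condition in (7) excludes only $O(L)$ pairs $(u,v)$. Indeed, $1$ and $a$ are independent over $\mathbb Q$. So $\xi_1=q/a+u$ is never an integer, and $\xi_n=(q+v+b)/a$ is an integer for at most one $v$. For $1<i<n$ we have $y_i=ua+v+\text{const}$, so $y_i\in a^{j_i}\mathbb Z$ confines $(u,v)$ to a line. Also $y_i\asymp L$ for $i\ge1$, so $y_i\in a^{\mathbb Z}b$ allows only $O(1)$ values of $y_i$, each of which determines $u$ or $v$. Hence (7) can be arranged.

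Now take a shortest sequence with these properties.

* If $\xi_i\equiv\xi_{i'}$ with $i<i'$, then $i\ge1$ by (7), and we could delete $\xi_i,\dots,\xi_{i'-1}$.
* If $\xi_{i'}\in a^{\mathbb Z}\xi_i$ with $i<i'$, we could delete $\xi_{i+1},\dots,\xi_{i'}$ and adjust $e_i$.
* If $\xi_i\equiv b$ with $i\ge1$, we could stop at $\xi_{i-1}$.

Lastly, $q$ does not conflict with $b$, since $b$ is irrational and $b<q<ab$. Together with (7), this excludes all conflicts. ∎

*Proof of Proposition 6 for irrational $a$.* Start from $[b,ab]$ and apply Lemma 8 successively to $\xi_1,\dots,\xi_n$. This gives an admissible $W$ that contains $\xi_0,\dots,\xi_n$ in its interior.

Choose a small positive $\varepsilon\notin\mathbb K$, and put
$$J=[-a\varepsilon,-\varepsilon],\qquad s_i=e_0+\dots+e_{i-1}\ \ (s_0=0),\qquad \varepsilon'=a^{s_{n+1}}\varepsilon .$$
By (6), the intervals
$$I_i=\xi_i+a^{s_i}J\quad(0\le i\le n),\qquad I_{n+1}=[b-a\varepsilon',\,b-\varepsilon']$$
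form a chain with $I_0\equiv J$. Make three changes to $W$.

1. Add $J$. Now $\operatorname{Dil}=1$ on the whole line, and $\operatorname{Per}$ has increased by $\operatorname{Per}1_J$.
2. Switch the chain. The excess in $\operatorname{Per}$ becomes $\operatorname{Per}1_{I_{n+1}}$.
3. Replace $[ab-a\varepsilon',ab]$ by its dilate $[b-\varepsilon',b]$. Since $ab\equiv b$, this lowers $\operatorname{Per}$ by exactly $\operatorname{Per}1_{I_{n+1}}$.

For small $\varepsilon$, the subtracted intervals are disjoint and lie in $W$. So the result is a set with $\operatorname{Per}=N$ and $\operatorname{Dil}=1$. The third change removes the boundary points $b$ and $ab$, and all new boundary points lie outside $\mathbb K$. This is a generic wavelet set of order $N$. ∎

Propositions 5 and 6 give 3 ⇒ 2, and Theorem 1 is proved.

## References

[A1] P. Auscher, *Wavelet bases for $L^2(\mathbb R)$ with rational dilation factor*, in Wavelets and Their Applications, Jones and Bartlett, 1992.

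[A2] P. Auscher, *Solution of two problems on wavelets*, J. Geom. Anal. 5 (1995).

[Ba] G. Battle, *Heisenberg proof of the Balian–Low theorem*, Lett. Math. Phys. 15 (1988).

[B1] M. Bownik, *On a problem of Daubechies*, Constr. Approx. 19 (2003).

[B2] M. Bownik, *Meyer wavelets for rational dilations*, arXiv:2501.17448.

[BR] M. Bownik and Z. Rzeszotnik, *Open problems in wavelet theory*, arXiv:1905.08230.

[CS] C. K. Chui and X. Shi, *Orthonormal wavelets and tight frames with arbitrary real dilations*, Appl. Comput. Harmon. Anal. 9 (2000).

[DL] X. Dai and D. Larson, *Wandering vectors for unitary systems and orthogonal wavelets*, Mem. Amer. Math. Soc. 134 (1998).

[D] I. Daubechies, *Ten Lectures on Wavelets*, SIAM, 1992.

[Do] R. G. Douglas, *Banach Algebra Techniques in Operator Theory*, 2nd ed., Springer, 1998.

[HNP] D. P. Hardin, M. C. Northington V and A. M. Powell, *A sharp Balian–Low uncertainty principle for shift-invariant spaces*, arXiv:1510.04855.

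[JM] R. Johnson and J. Moser, *The rotation number for almost periodic potentials*, Comm. Math. Phys. 84 (1982).

[K] E. R. van Kampen, *On almost periodic functions of constant absolute value*, J. London Math. Soc. 12 (1937).

[LT] M. Ludewig and G. C. Thiang, *Large-scale geometry obstructs localization*, J. Math. Phys. 63 (2022).

[R] R. Resta, *Quantum-mechanical position operator in extended systems*, Phys. Rev. Lett. 80 (1998).

[S] K. Seip, *Wavelets in $H^2(\mathbb R)$: sampling, interpolation, and phase space density*, in Wavelets: A Tutorial in Theory and Applications, Academic Press, 1992.
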